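# Maximal failure of selection for the transport equation at the Osgood threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every concave modulus of continuity that fails the Osgood condition, we construct a divergence-free field on $\mathbb T^d$, $d\ge2$, with that modulus, such that every Markov operator is a limit point of the regularized solution operators. The same field works for all mollifiers, for vanishing diffusivity, and for any combination of the two. In particular, selection fails for every nonconstant initial datum. We also obtain autonomous counterexamples with the same regularity in dimensions at least three.

## 1. Introduction

Let $b(t,\xi)$ be a continuous divergence-free field on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, 1-periodic in $t$. We regularize the transport equation $\partial_tu+b\cdot\nabla u=0$ by

$$\partial_tu+b^\varepsilon\cdot\nabla u=\kappa\Delta u,\qquad u(0)=u_0,\qquad b^\varepsilon(p)=\int b(p-\varepsilon h)\,d\rho(h).\tag{1}$$

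Here $p=(t,\xi)$, and $\varepsilon,\kappa\ge0$ are not both zero. The *kernel* $\rho$ is any signed measure on $\mathbb R^{1+d}$ of mass one with

$$\|\rho\|_*:=\int(1+|h|^2)\,d|\rho|+|\nabla_\xi\rho|(\mathbb R^{1+d})<\infty.$$

This includes all standard mollifiers in space or in space-time, Gaussians, and ball averages.

The operator $S_{\varepsilon,\kappa}u_0=u(1)$ is a *Markov operator*: a positivity-preserving operator on $L^2$ that preserves constants and integrals. So is every weak limit of these operators.

A *modulus* is a continuous, concave, nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ vanishing only at $0$. It is *non-Osgood* if $\int_0^1dr/\omega(r)<\infty$. If $b$ has an Osgood modulus, bounded solutions of the transport equation are unique [AB], so all the regularizations (1) have the same limit.

### Previous results

Ciampa, Crippa and Spirito [CiCS] constructed an unbounded autonomous field on $\mathbb R^3$ and a specially designed smooth approximation with two limits. They asked whether convolution or vanishing diffusivity selects a solution. De Lellis and Giri [DG] gave a bounded example, and Pitcho [P] a dense set of examples, again with specially designed approximations.

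Colombo, Crippa and Sorella [CoCS] answered both questions negatively in $C^\alpha$, for each $\alpha<1$, with at least two limits for a particular datum. Their field for convolution depends on a $C^1$ bound for the kernel. They posed as open the failure of vanishing diffusivity selection for *every* nonconstant datum, with $\alpha<1$ arbitrary. Partial results are in [AV] ($\alpha<1/3$) and [HT] (bounded fields).

Galeati, Giovagnini and Sorella [GGS] obtained, in $C^\alpha$, two zero-noise limits for starting points outside a set of small measure. They treat several types of noise and give an autonomous version.

For arbitrary non-Osgood moduli, Colombo and Kumar [CK] proved nonuniqueness of flows and of $L^1$ solutions. Liss, Luan and Tan [LLT] proved nonuniqueness of bounded solutions, and anomalous dissipation with a field depending on the datum. These theorems do not give failure of selection. Total dissipation of all data is known in $C^\alpha$ [HR].

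### New results

**Theorem A.** *Let $d\ge2$ and let $\omega$ be a non-Osgood modulus. There is a divergence-free field $b$, 1-periodic in time and smooth except at finitely many times per period, with $|b(p)-b(q)|\le C\omega(|p-q|)$ in space-time, such that the following hold.*

1. *For every Markov operator $P$ there is a sequence $\ell_k\to0$ such that, for every kernel and all $\varepsilon_k,\kappa_k\ge0$ with $\ell_k/k\le\max(\varepsilon_k,\sqrt{\kappa_k})\le\ell_k$,*
$$S_{\varepsilon_k,\kappa_k}u_0\rightharpoonup Pu_0\quad\text{for all }u_0\in L^2.$$
2. *For every measure-preserving map $\mathcal T$ of $\mathbb T^d$, invertible or not, there is a sequence $\varepsilon_k\to0$ such that, for every kernel, the time-one flow maps of $b^{\varepsilon_k}$ converge to $\mathcal T$ in measure.*
3. *For every Markov operator $P$ there is a sequence $\kappa_k\to0$ such that $S_{0,\kappa_k}u_0\to Pu_0$ strongly in $L^2$ for all $u_0\in L^2$.*

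The hypothesis on $\omega$ is necessary, and the set of limit operators is the largest possible.

For bounded $u_0$, Ryff's theorem [R] identifies the limit points of $u(1)$: they are all functions $v$ with $\int\beta(v)\le\int\beta(u_0)$ for every convex $\beta$. By weak compactness, each is the final value of a limit solution of the transport equation. Thus every nonconstant datum has a continuum of limits, which solves the problem of [CoCS].

Taking $Pu_0=cu_0+(1-c)\int u_0$ in part 3 shows that any prescribed fraction of the variance is dissipated along some sequence, for all data at once. Unlike in [HR, LLT], this concerns subsequences, as it must for such a field.

The next theorem directly strengthens the main theorems of [CiCS].

**Theorem B.** *Let $B(\zeta,\xi)=(1,b(\zeta,\xi))$, an autonomous divergence-free field on $\mathbb T^{d+1}$ with modulus $C\omega$. There is a countable family of measure-preserving flows $Z^\alpha$ of $B$, with sequences $\ell_k^\alpha\to0$, such that the following holds.*

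*For every mollifier $\rho\in C_c^\infty(\mathbb R^{d+1})$, every $U_0\in L^2$, and all parameters with $\max(\varepsilon_k,\sqrt{\kappa_k})=\ell^\alpha_k$, the solutions of*
$$\partial_tU+B^{\varepsilon_k}\cdot\nabla U=\kappa_k\Delta U,\qquad U(0)=U_0,$$
*converge to $U_0\circ(Z^\alpha_t)^{-1}$ in $C([0,T];L^2)$ for every $T$. The flows of $B^{\varepsilon_k}$ with $\varepsilon_k=\ell_k^\alpha$ converge to $Z^\alpha$ in $L^\infty(0,T;L^1)$. Unless $U_0$ depends only on $\zeta$, the limit solutions take infinitely many different values at $t=1$.*

### Method

As in [CoCS], we run a cascade forward and backward, and insert operations at sparse scales. There are two further ingredients.

The first is a version of the Peano snake of Alberti, Crippa and Mazzucato [ACM]. It shrinks the cross-sections of a strip at bounded Lipschitz cost per scale. Once they are small, they can be rearranged cheaply.

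The second is the degeneracy of the $L^p$ Hofer metric, due to Eliashberg and Polterovich [EP]. It lets us undo each rearrangement exactly, using a stream function that is arbitrarily small in $L^2$. A regularization at the matching scale resolves the rearrangement but suppresses its undoing.

## 2. Tools

### 2.1 Moves

Use coordinates $\xi=(x,y,z)$, where $z$ is absent if $d=2$. A *Hamiltonian* is a smooth function $\varphi(s,\xi)$, $s\in[0,1]$, vanishing for $s$ near $0$ and $1$. It *generates* the time-one map of $\nabla^\perp\varphi=(\partial_y\varphi,-\partial_x\varphi,0)$. It has *size* $(K,r)$ if

$$|\varphi|\le Kr^2,\qquad|\nabla\varphi|+|\partial_s\nabla\varphi|\le Kr,\qquad|\nabla^2\varphi|\le K.$$

Running $\varphi$ for a duration $\lambda$ gives the *move* $v=\lambda^{-1}\nabla^\perp\varphi((t-t_0)/\lambda,\cdot)$, extended by zero in time. Its stream function has space-time $L^2$ norm $\lambda^{-1/2}\|\varphi\|_2$.

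Put
$$\tau(r)=r+\frac r{\omega(r)},\qquad\Theta_n=\sum_{i\ge n}\tau(5^{-i}).$$
Since $\int_{r/5}^rds/\omega(s)\ge4r/(5\omega(r))$, the numbers $\Theta_n$ are finite and tend to zero.

**Lemma 1.** *If $\varphi$ has size $(K,r)$ and $\tau(r)\le\mu\lambda$, then*
$$\|v\|_\infty\le\mu K,\qquad\int\|\nabla_{t,\xi}v\|_\infty\,dt\le(1+\mu)K,\qquad[v]_\omega\le(2+\mu)\mu K,$$
*where $[v]_\omega=\sup|v(p)-v(q)|/\omega(|p-q|)$.*

*Proof.* We have $|v|\le Kr/\lambda$ and $|\nabla_{t,\xi}v|\le(1+\mu)K/\lambda$. Hence $|v(p)-v(q)|\le(2+\mu)K\lambda^{-1}\min(r,|p-q|)$. Concavity and monotonicity give $\min(r,s)\le r\omega(s)/\omega(r)$. ∎

### 2.2 The snake

For an integer $N\ge1$, let $\Pi_N(x,y)=(Nx,y)$, with $x\in\mathbb T$.

**Lemma 2.** *Let $0<a<a'$. There are a constant $C$ and Hamiltonians $H_i$, $i\ge0$, on $\mathbb T\times\mathbb R$, supported in $\{|y|<a'\}$ and of size $(C,5^{-i})$, with the following property. Let $G_i$ be the map obtained by running $H_0,\dots,H_{i-1}$ in order. Then $\Psi_i=\Pi_{25^i}\circ G_i^{-1}$ satisfies*
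$$|\nabla\Psi_i|\le C5^i,\qquad|\nabla^2\Psi_i|\le C25^i\qquad\text{on }G_i(\{|y|\le a\}).$$

*Proof.* We use two standard facts.

* Two smooth positive area forms on a connected open planar set, whose difference has compact support and integral zero, are related by a compactly supported diffeomorphism (Moser [M]).
* Every compactly supported area-preserving diffeomorphism of an open square is generated by a compactly supported Hamiltonian. This follows from Smale's theorem [S] and Moser's argument.

Rescaling $y$, assume $a'=1/2$. Fix $a<a_1<1/2$, and put
$$Q=[0,1]\times[-\tfrac12,\tfrac12],\qquad R=[0,1]\times[-a,a],\qquad R_1=[0,1]\times[-a_1,a_1].$$
A *band* is a smooth embedding $\gamma:R_1\to Q$ with Jacobian $1$ that sends the ends $x=0,1$ into open sides of $Q$ and the rest into the interior. We also require that the two components of $Q\setminus\gamma(R_1)$ have equal area.

*Step 1: comparing bands.* Suppose two bands $\gamma,\gamma'$ agree near their ends. We claim that $\gamma'=h\circ\gamma$ on $R$, for some area-preserving diffeomorphism $h$ compactly supported in the interior of $Q$.

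The smooth Schoenflies theorem and uniqueness of tubular neighbourhoods give a diffeomorphism $h_0$, equal to the identity near $\partial Q$, with $h_0\circ\gamma=\gamma'$ on $R_1$. Its Jacobian is $1$ on $\gamma(R_1)$ and near $\partial Q$. Hence $\det\nabla h_0-1$ has compact support in the two components of $\operatorname{int}Q\setminus\gamma(R)$. Its integral over each vanishes, by the equal-area condition. Correcting $h_0$ by Moser's theorem in each component proves the claim.

*Step 2: three model bands.* There are bands $\gamma_\nu$, $\nu\in\{0,\pm1\}$, equal to the identity near $x=0$, and equal to the rotation of $Q$ by $\nu\pi/2$ near $x=1$.

Take $\gamma_0=\mathrm{id}$. For $\nu=\pm1$, start with any smooth embedding that has this behaviour at the ends and sends the rest into the interior. Push forward area measure to its image. Extend this density to a smooth positive density on $Q$, equal to $1$ near $\partial Q$, with mass $1/2-a_1$ on each complementary component. Then compose with a Moser diffeomorphism taking this density to $1$.

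*Step 3: refinement.* Divide $Q$ into 25 squares, and order them as follows for $\nu=0$ and $\nu=1$ respectively:

$$\begin{matrix}3&4&15&16&17\\2&5&14&19&18\\1&6&13&20&25\\8&7&12&21&24\\9&10&11&22&23\end{matrix}\qquad\qquad\begin{matrix}3&4&25&22&21\\2&5&24&23&20\\1&6&17&18&19\\8&7&16&15&14\\9&10&11&12&13\end{matrix}$$

For $\nu=-1$, reflect the second array in the horizontal axis. Each small square has an entry side and an exit side. These determine a type $\nu_k$, and an orientation-preserving similarity $\Gamma_k$ from $Q$ onto the $k$th square taking the left side to the entry side. Define
$$\gamma_\nu'(x,y)=\Gamma_k\gamma_{\nu_k}(25x-k+1,y)\qquad\text{for }k-1\le25x\le k.$$
The pieces join smoothly and have Jacobian $1$. Each small square contributes equal areas to the two sides of $\gamma'_\nu$. So $\gamma'_\nu$ is a band.

*Step 4: reaching the refinement.* Let $\chi$ be an even cutoff, compactly supported in the diamond $\{|x|+|y|<1/2\}$ and equal to $1$ near $\{0\}\times[-a_1,a_1]$. The time-one map of the stream function $(\log5)\,xy\,\chi$ preserves both half-diamonds, and equals $(5x,y/5)$ near that segment. Call it a *pinch*. The diamonds belonging to distinct edges of a square grid are disjoint.

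Apply a pinch at the entry side and at the exit side of $Q$. This preserves $Q$ and takes $\gamma_\nu$ to a band that agrees with $\gamma'_\nu$ near its ends. By Step 1, a further Hamiltonian map $h_\nu$, supported inside $Q$, takes it to $\gamma'_\nu$ on $R$.

*Step 5: iteration.* Suppose the squares of side $5^{-i}$ in $\mathbb T\times[-\frac12,\frac12]$ form a closed chain, with similarities $\Gamma_k$ and types $\nu_k$, and that
$$G_i(x,y)=\Gamma_k\gamma_{\nu_k}(25^ix-k+1,y)\qquad\text{for }k-1\le25^ix\le k,\ |y|\le a.$$
This holds for $i=0$. Let $H_i$ first perform a rescaled pinch on every edge crossed by the chain, and then a rescaled $h_{\nu_k}$ in every square. By Step 4, the formula then holds for $i+1$.

Only finitely many model Hamiltonians and bands occur, and simultaneous copies have disjoint supports. The bounds on $H_i$ follow by scaling. Those on $\Psi_i$ follow because, up to a translation, $\Psi_i=\gamma_{\nu_k}^{-1}\circ\Gamma_k^{-1}$ on the $k$th piece. ∎

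### 2.3 Undoing a map with a small stream function

Let $I=(-3/8,3/8)$ and $\Omega=(0,1)\times I\times(0,1)^{d-2}$. Below, $m\ge8$ is always a power of two.

**Lemma 3.** *Let $\pi$ permute the dyadic intervals of length $1/m$ in $I$ by translations, and let it act on the $y$ coordinate of $\Omega$. For each $\eta>0$ there is a map $g$, generated by a Hamiltonian compactly supported in $\Omega$, such that:*

* *$\int_\Omega|g^{-1}-\pi^{-1}|<\eta$;*
* *for every $\delta>0$, the map $g^{-1}$ is generated by a Hamiltonian compactly supported in $\Omega$ with $L^2$ norm less than $\delta$.*

*Proof.* Let $\mathcal G$ be the group of maps generated by Hamiltonians compactly supported in $\Omega$. Let $\mathcal N$ consist of those having generators of arbitrarily small $L^2$ norm.

If $\psi,\psi'$ have flows $\phi_s,\phi_s'$, and $f\in\mathcal G$, then $\phi_s\phi'_s$, $\phi_s^{-1}$ and $f\phi_sf^{-1}$ are the flows of
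$$\psi+\psi'\circ\phi_s^{-1},\qquad-\psi\circ\phi_s,\qquad\psi\circ f^{-1}.$$
Thus $\mathcal N$ is a subgroup. Let $\Omega'$ be one of the three boxes obtained by cutting $\Omega$ at $x=1/3$ and $x=2/3$.

*Commutators.* We show that $[f,h]=fhf^{-1}h^{-1}$ lies in $\mathcal N$ whenever $f,h\in\mathcal G$ are compactly supported in $\Omega'$. This is the argument of [EP].

Both supports lie in $D\times Z_0$, where $Z_0$ is compact and $D$ is a closed topological disc with smooth boundary and width less than $1/3$. A horizontal translation path $D+c(s)e_1$ inside $(0,1)\times I$ moves $D$ off itself. It has stream function $c'(s)y$.

Multiply this function by a cutoff equal to $1$ near the moving curve $\partial D+c(s)e_1$, and by a cutoff in $z$ equal to $1$ on $Z_0$. If the first cutoff has thin support, the resulting Hamiltonian $\psi$ is as small in $L^2$ as we wish. For $z\in Z_0$, its flow still translates $\partial D$, so it takes $D$ onto the translated disc. Hence the generated map $\phi$ moves $D\times Z_0$ off itself.

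It follows that $\phi f^{-1}\phi^{-1}$ commutes with $h$. Therefore
$$[f,h]=[[f,\phi],h].$$
The right side is a product of four conjugates of $\phi^{\pm1}$, so it has a generator of norm at most $4\|\psi\|_2$.

*Approximation.* The measure-preserving bijections of $\Omega$, modulo null sets, form a topological group under convergence in measure.

A half-turn of a rectangle is a limit in measure of Hamiltonian maps supported in that rectangle. Indeed, normalize the rectangle to $[-1,1]^2$ and let $q=(x^{2p}+y^{2p})^{1/p}$, with $p$ a large integer. Since $q$ is even and 2-homogeneous, all its orbits have the same period, and the half-period map is $-\mathrm{id}$. Use the stream function $\beta(q)$, where $\beta$ is constant near $0$, vanishes near $[1,\infty)$, and has derivative $1$ on most of $(0,1)$. If $d>2$, also multiply by a cutoff in $z$.

Exchanging two adjacent congruent rectangles by translations is a product of three half-turns. So every interval permutation, acting on $\Omega'$ only, is a limit of elements of $\mathcal G$ supported in $\Omega'$.

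After each interval is halved, $\pi$ is an even permutation, hence a product of commutators of permutations. Thus its action on $\Omega'$ lies in the closure of $\mathcal N$. Multiplying over the three boxes gives $\pi\in\overline{\mathcal N}$, which proves the lemma. ∎

### 2.4 Permutations and Markov operators

A *dyadic permutation* $\sigma$ of $\mathbb T^d$ permutes the dyadic cubes of some side $1/m$ by translations. Write $U_\sigma f=f\circ\sigma^{-1}$, and let $E_m$ average over the cubes of side $1/m$.

A *frame* is a coordinate system $(x,y,z)$ obtained by permuting the standard coordinates and possibly shifting $y$ by $1/4$. Its *core* is $\{|y|\le3/8\}$. A dyadic permutation is *elementary* in this frame if it preserves $x,z$ and is the identity outside the core.

**Lemma 4.**

(a) *There is a list of $6d-3$ frames such that every dyadic permutation is a composition of elementary permutations in these frames, in order.*

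(b) *There is a list of $2d$ frames such that every $E_m$ is the product of the following operators, one per frame: average in $y$ over dyadic intervals of length $1/m$ in the core, and do nothing outside it.*

(c) *For each Markov operator $P$ there are dyadic permutations $\sigma^{(m)}$ such that $E_mU_{\sigma^{(m)}}\to P$ strongly and $U_{\sigma^{(m)}}\to P$ weakly.*

*Proof.* (a) We use the classical routing argument. Consider the lines of cubes in the first direction. For each cube, join its line of origin to its line of destination. This gives an $m$-regular bipartite multigraph, which has a proper edge colouring with $m$ colours by König's theorem.

Move each cube along its line to the position given by its colour. Then permute within the transverse layers, and finally along lines again. By induction on $d$, we obtain $2d-1$ permutations along lines, in the directions $1,\dots,d,\dots,1$.

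Each permutation along lines is a product of three, supported in $I$, $I+1/4$ and $I$. The first moves the cubes destined for $[3/8,5/8]$ out of $[-3/8,-1/8]$. The second puts them in their final places. The third sorts the remaining cubes.

(b) Use both arcs $I$ and $I+1/4$ in each direction.

(c) This is essentially Brown's approximation theorem [Br]. We have $E_mPE_m\to P$ strongly, and $E_mPE_m$ is given by a doubly stochastic matrix. By Birkhoff's theorem, approximate it within $1/m$ in operator norm by a doubly stochastic matrix with dyadic rational entries. The latter represents $E_mU_{\sigma^{(m)}}E_m$ for some finer dyadic permutation $\sigma^{(m)}$. Both assertions follow because $E_m\to\mathrm{id}$ strongly. ∎

## 3. Construction of the field

### 3.1 Layout

Divide $[0,1]$ into $L=8d-3$ equal *blocks*, with midpoints $t_l$. Assign to them the frames of Lemma 4(a), followed by those of Lemma 4(b). In each block we work in its own frame. The singular times will be $\Sigma=\{t_l\}+\mathbb Z$.

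For $j\ge1$ put $T_j=2^{-j-4}/L$. In every block, *stage $j$* divides $[t_l-8T_j,t_l-4T_j]$ into four consecutive slots of length $T_j$, called

$$\text{snake},\qquad\text{gate},\qquad\text{pause},\qquad\text{undo}.$$

On the mirror image of the snake slot, set $b(t_l+t,\cdot)=-b(t_l-t,\cdot)$. The other slots are not mirrored. The field vanishes whenever no move is specified, in particular during pauses.

### 3.2 One stage

Let $a_j=3/8+2^{-j-4}$. Let $H_{j,i},\Psi_{j,i}$ be given by Lemma 2 with $(a,a')=(a_j,a_{j-1})$.

Stage $j$ starts from an area-preserving diffeomorphism $F_{j-1}$ in the variables $(x,y)$, and integers $N_j,n_{j-1}$. These are common to all blocks. Initially $F_0=\mathrm{id}$, $N_1=1$ and $n_0=0$.

**Snake.** For all $i\ge0$ define Hamiltonians and durations

$$\varphi_{j,i}=N_j^{-1}H_{j,i}\circ\Pi_{N_j}\circ F_{j-1}^{-1},\qquad\lambda_{j,i}=T_j\Big(\frac{\tau(5^{-n_{j-1}-i})}{2\Theta_{n_{j-1}}}+2^{-i-2}\Big).\tag{2}$$

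The durations sum to $T_j$. We maintain the inductive hypothesis that $\varphi_{j,i}$ has size $(K_j,5^{-n_{j-1}-i})$ for all $i$; it holds for $j=1$. Lemma 1 applies to these moves with $\mu=2\Theta_{n_{j-1}}/T_j$.

Let $F_{j,i}$ be $F_{j-1}$ followed by the first $i$ moves. Then $F_{j,i}=F_{j-1}$ on $\{|y|\ge a_{j-1}\}$. The map $\Pi_N$ intertwines the flows of $N^{-1}H\circ\Pi_N$ and $H$. Consequently

$$\Xi_{j,i}:=\Pi_{25^iN_j}\circ F_{j,i}^{-1}=\Psi_{j,i}\circ\Pi_{N_j}\circ F_{j-1}^{-1}.$$

For a constant $c_j$ independent of $i$, Lemma 2 therefore gives

$$|\nabla F_{j,i}^{-1}|\le|\nabla\Xi_{j,i}|\le c_j5^i,\qquad|\nabla^2\Xi_{j,i}|\le c_j25^i\qquad\text{on }F_{j,i}(\{|y|\le a_j\}).\tag{3}$$

Since $\det\nabla\Xi_{j,i}=25^iN_j$, inverting this $2\times2$ matrix also gives

$$|\partial_yF_{j,i}|\le c_j5^{-i}\qquad\text{on }\{|y|\le a_j\}.\tag{4}$$

We run the first $n=n_j$ moves consecutively from the start of the slot. Put
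$$r=r_j=5^{-n},\qquad F_j=F_{j,n},\qquad N_{j+1}=\Lambda\,25^nN_j.$$
The positive integers $n$ and $\Lambda$ will be chosen in §3.4.

**Gate.** Each block is assigned an elementary permutation $\sigma$, of some mesh $1/m$. Over each dyadic cube in $(x,z)$, it acts by an interval permutation $\pi$. For each of these finitely many $\pi$, fix a model map and a model Hamiltonian $\psi$ generating it, from Lemma 3 with $\eta=1/j$.

Let $M=m25^nN_j$. On each cell
$$(k/M,(k+1)/M)\times I\times\big(z_0+(0,1/m)^{d-2}\big),\qquad z_0\in m^{-1}\mathbb Z^{d-2},$$
place the appropriate model in the form $M^{-1}\psi(s,Mx-k,y,m(z-z_0))$. The resulting Hamiltonian generates a map $g$ with

$$\int_{\mathbb T^d}\operatorname{dist}(g^{-1},\sigma^{-1})\le1/j.\tag{5}$$

Compose this Hamiltonian with $F_j^{-1}$, and run it for a duration $\lambda_*\le T_j$ at the end of the gate slot. It generates $F_jgF_j^{-1}$. By (3), it has size $(K,r)$ with $K$ independent of $n$.

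**Undo.** Make the same construction with the small generators of the inverse models from Lemma 3, and run it for the duration $T_j$. This generates exactly $F_jg^{-1}F_j^{-1}$. Its size is $(K',r)$ with $K'$ independent of $n$. By choosing the small generators suitably, we can make the $L^2$ norm of its stream function smaller than any prescribed positive multiple of $r^2$, for all $n$ at once.

Thus the flow from the start of the block to the end of the undo slot is $F_j$.

### 3.3 Estimates uniform in $n$

Let $b_j$ be the smooth periodic field consisting, in every block, of all earlier stages together with the snake, mirrored snake and gate of stage $j$. It omits the undo move of stage $j$ and all later stages.

A *test function* for a block is a smooth $f$ with $|f|\le1$ that vanishes near $\{|y|=3/8\}$. Test functions are $L^2$-dense in the unit ball of $L^\infty$. Each vanishes on $\{a_j\le|y|\le a_{j-1}\}$ for all large $j$, which we assume whenever we use it.

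Define two solutions of $\partial_tw+b_j\cdot\nabla w=0$:

* $w^-[f]$ equals $f$ at the start of the block, and is considered until the end of the pause.
* $w^+[f]$ equals $f$ at the end of the block, and is considered from the start of the pause.

During the pause,

$$w^-[f]=f\circ g^{-1}\circ F_j^{-1},\qquad w^+[f]=f\circ F_j^{-1}.\tag{6}$$

**Lemma 5.** *There are a constant $C_j\ge\max(c_j,1/T_j)$, determined by the earlier stages, and a constant $C_j'\ge C_j$, depending also on the assigned permutations and gate models, such that the following hold for all $n,\lambda_*$ with $\tau(r)\le\lambda_*\le T_j$.*

(a) *The bound $|\nabla w|\le C_j\|\nabla f\|_\infty/r$ holds for $w=w^+[f]$, and for $w=w^-[f]$ until the gate move begins.*

(b) *There is a 1-periodic function $W$, with $1\le W\le C_j'/r$, such that $|\nabla_{t,\xi}w^\pm[f]|\le\|\nabla f\|_\infty W(t)$ and, for all $h\in\mathbb R^{1+d}$,*
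$$\int_0^1W(t)\sup_\xi|b_j((t,\xi)-h)-b_j(t,\xi)|\,dt\le C_j'\Big(\frac{|h|}r+\frac{|h|^2}{r^2}\Big).$$

*Proof.* After $i$ snake moves, and at the mirror time, the relevant solution is $f\circ F_{j,i}^{-1}$. Its gradient is at most a constant times $5^i\|\nabla f\|_\infty$. To see this, use (3) on the image of $\{|y|\le a_j\}$, use $F_{j,i}=F_{j-1}$ on $\{|y|\ge a_{j-1}\}$, and note that $f=0$ in between. During one move the gradient grows by at most $e^{K_j}$, and the earlier stages form a fixed smooth field. This proves (a).

Now let $C$ denote constants with the dependence allowed for $C_j'$. Let $W_0=5^i$ during move $i$ and its mirror image, $W_0=5^n$ between the last snake move and its mirror image, and $W_0=1$ elsewhere. The gate multiplies gradients by at most $e^K$, and $\|b_j\|_\infty\le C$ by Lemma 1. So the gradient bound in (b) holds with $W=CW_0$.

Cut the time axis at the endpoints of the stage-$j$ snake moves and their mirror images. Each resulting interval has length at least $\lambda_0=T_j2^{-n-2}$. On each, $\int\|\nabla_{t,\xi}b_j\|_\infty dt\le C$ by Lemma 1.

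If $|h|\le\lambda_0$, a shifted interval meets only itself and its neighbours. The integral in (b) is then at most
$$C|h|\sum_{i\le n}5^i\le C|h|/r.$$
If $|h|>\lambda_0$, it is at most $C5^n\le C5^n4^n|h|^2\le C|h|^2/r^2$. ∎

### 3.4 Choice of parameters

Assign a tuple $\alpha=(\sigma_1,\dots,\sigma_L)$ of elementary permutations, one per block, to each odd $j$. Assign a pair $(\sigma,m)$, with $\sigma$ a dyadic permutation, to each even $j$. Do this so that every tuple and every pair occurs infinitely often.

At stage $j$, the constant $C_j$ is already known. Make the following choices in order.

**(i) The gates.** If $j$ is odd, use the assigned tuple, fix the gate models, and put $\theta_j=1/(jC_j')$.

If $j$ is even, first put $\theta_j=1/(jC_j)$, and choose a power of two
$$q_j\ge jC_j/(\theta_j\sqrt{T_j}).\tag{7}$$
In the first $6d-3$ blocks, use a fixed factorization of $\sigma$ from Lemma 4(a). In the last $2d$ blocks, use the following *digit swap*. Divide each dyadic $y$-interval of length $1/m$ in the core into $q_j^2$ equal intervals, indexed lexicographically by $(k,k')\in\{1,\dots,q_j\}^2$, and exchange $(k,k')$ with $(k',k)$. Then fix the gate models.

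In both cases put $\lambda_*=(C_j')^{-2}$ and $\delta_j=\theta_j^2/j$. Write $e_j=\delta_jr^2$. The $L^2$ norms below are over one time period and include all blocks.

**(ii) The undo moves.** Choose their models so that their total stream function has $L^2$ norm at most $e_j/4$, for every $n$.

**(iii) The integer $\Lambda$.** We have
$$\varphi_{j+1,i}=N_{j+1}^{-1}H_{j+1,i}\circ\Pi_\Lambda\circ\Xi_{j,n},\qquad N_{j+1}^{-1}\le r^2/\Lambda.$$
Hence $|\varphi_{j+1,i}|\le C\Lambda^{-1}r^225^{-i}$, with $C$ independent of $\Lambda,n,i$. Also $\lambda_{j+1,i}\ge T_{j+1}2^{-i-2}$.

So the stream functions of all possible snake moves of stage $j+1$, with their mirror images, have total $L^2$ norm at most $C\Lambda^{-1}r^2$. Choose $\Lambda$ to make this at most $e_j/4$.

These Hamiltonians are supported in $F_j(\{|y|<a_j\})$. By (3) and the chain rule, they have size $(K_{j+1},5^{-n-i})$, with $K_{j+1}$ **independent of $n$**. This continues the inductive hypothesis.

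**(iv) The integer $n$.** All size constants are now fixed. Since $\tau(5^{-n})$ and $\Theta_n$ tend to zero, we can take $n$ so large that:

* $\tau(r)\le\lambda_*$;
* the gate and undo moves of stage $j$, and all possible snake moves of stage $j+1$, have $[\,\cdot\,]_\omega\le1$;
* if $j\ge2$, the $L^2$ norm of the stream function of the stage-$j$ gates, plus $e_j$, is at most $e_{j-1}/2$.

The second condition uses Lemma 1. The third is possible because both terms are $O(r^2)$.

This completes the construction. The moves have disjoint time supports and uniformly bounded $\omega$-seminorms; for the first snake this follows directly from Lemma 1. Any two space-time points involve at most two moves, so $[b]_\omega<\infty$. The field is divergence-free and smooth for $t\notin\Sigma$.

Write each move as the divergence of an antisymmetric matrix whose operator norm is the absolute value of its stream function. By (ii)–(iv), the potential of $b_{j+1}-b_j$ has $L^2$ norm at most $e_j-e_{j+1}$. Summing gives

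$$b-b_j=\operatorname{div}A_j,\qquad A_j\text{ antisymmetric},\qquad\|A_j\|_{L^2((0,1)\times\mathbb T^d)}\le\theta_j^2r_j^2/j.\tag{8}$$

## 4. Proof of Theorem A, parts 1 and 2

**Lemma 6.** *Let $v,v_1$ be bounded divergence-free fields on a torus, with $v-v_1=\operatorname{div}A$, where $A$ is antisymmetric and Lipschitz in space. Let $u$ solve $\partial_tu+v\cdot\nabla u=\kappa\Delta u$ with $|u|\le1$, and let $w$ be Lipschitz with $|w|\le1$. Then, with space-time norms over $[s,t]$,*

$$\begin{aligned}\|(u-w)(t)\|_2^2\le{}&\|(u-w)(s)\|_2^2+4\|\partial_tw+v_1\cdot\nabla w\|_{L^1}\\&+\kappa\|\nabla w\|_{L^2}^2+\kappa^{-1}\|A\|_{L^2}^2\|\nabla w\|_\infty^2.\end{aligned}$$

*If $\kappa=0$, the same holds without the last line, provided $v=v_1$ is Lipschitz in space.*

*Proof.* Put $e=u-w$. By antisymmetry, $\int e\,(\operatorname{div}A)\cdot\nabla w=-\int(A\nabla e)\cdot\nabla w$. The energy identity gives

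$$\begin{aligned}\frac d{dt}\|e\|_2^2\le{}&-2\kappa\|\nabla e\|_2^2+2\|\nabla e\|_2\big(\kappa\|\nabla w\|_2+\|A\|_2\|\nabla w\|_\infty\big)\\&+4\|\partial_tw+v_1\cdot\nabla w\|_1.\end{aligned}$$

Apply Young's inequality and integrate. ∎

### The limit solutions

Each interval between consecutive singular times contains one block endpoint. On that interval, let $\Phi_t$ be the smooth flow of $b$ that equals the identity at this endpoint.

Fix a tuple $\alpha=(\sigma_1,\dots,\sigma_L)$, and extend it periodically. For $t\ge0$ outside $\Sigma$, set

$$Y_t=\Phi_t\circ\sigma_k\circ\dots\circ\sigma_1,\qquad k=\#(\Sigma\cap(0,t)).$$

Then $Y_1=\sigma_L\circ\dots\circ\sigma_1$ and $Y_{t+1}=Y_t\circ Y_1$.

In this section, $j\to\infty$ through the odd stages assigned to $\alpha$. The regularization parameters satisfy

$$\|\rho\|_*\le R,\qquad\theta_jr_j/j\le\ell:=\max(\varepsilon,\sqrt\kappa)\le\theta_jr_j,\tag{9}$$

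where $R$ is arbitrary but fixed.

**Proposition 7.** *For every $f\in L^2$ and every $t\ge0$ outside $\Sigma$, the solution of (1) with datum $f$ satisfies $u(t)\to f\circ Y_t^{-1}$ in $L^2$, uniformly under (9).*

*Proof.* By linearity, density and $L^2$ contraction, assume $|f|\le1$. Fix an integer $T>t$ and $\eta>0$. Put $f_0=f$ and $f_l=f_{l-1}\circ\sigma_l^{-1}$. For block $l$, choose test functions with
$$\|f_l^--f_{l-1}\|_2\le\eta,\qquad\|f_l^+-f_l\|_2\le\eta.$$
Constants $C$ below may depend on these functions, $T$ and $R$, but not on $j$.

Define a Lipschitz function $w_j$ on $[0,T]\times\mathbb T^d$ as follows. In block $l$, use $w^-[f_l^-]$ before the stage-$j$ pause and $w^+[f_l^+]$ after it. During the pause, interpolate linearly in time between the two. In the last quarter of the block, where $b=0$, replace the constant value $f_l^+$ by the linear interpolation from $f_l^+$ to $f_{l+1}^-$.

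Then $|w_j|\le1$. Since $b_j=b$ at distance more than $8T_j$ from $\Sigma$,

$$\limsup_j\|w_j(t')-f\circ Y_{t'}^{-1}\|_2\le\eta\qquad\text{for }t'\in[0,T]\setminus\Sigma.\tag{10}$$

Lemma 5(b), together with $C_j'\ge1/T_j$, gives $\|\nabla_{t,\xi}w_j\|_\infty\le CC_j'/r_j=C/(j\theta_jr_j)$. Hence (8) and (9) imply

$$\big(\ell+\ell^{-1}\|A_j\|_{L^2}\big)\|\nabla_{t,\xi}w_j\|_\infty\le C/j.\tag{11}$$

The function $w_j$ solves the transport equation for $b_j$ except during the interpolations. By (5) and (6), each interpolation contributes at most $2\eta+C/j$ to the $L^1$ norm of the residual.

To replace $b_j$ by $b_j^\varepsilon$, apply Lemma 5(b) to the shift $\varepsilon h$ and integrate against $|\rho|$. The additional error is at most $CC_j'\theta_j=C/j$. Thus

$$\|\partial_tw_j+b_j^\varepsilon\cdot\nabla w_j\|_{L^1}\le4LT\eta+C/j.\tag{12}$$

Now apply Lemma 6 with $v=b^\varepsilon$, distinguishing two cases.

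* If $\ell=\sqrt\kappa$, take $v_1=b_j^\varepsilon$ and $A=A_j^\varepsilon$. Then $\|A\|_{L^2}\le C\|A_j\|_{L^2}$.
* If $\ell=\varepsilon$, take $v_1=v$ and $A=0$. Putting the derivative on the kernel gives $\|b^\varepsilon-b_j^\varepsilon\|_{L^2}\le C\varepsilon^{-1}\|A_j\|_{L^2}$. By (11), estimate (12) then also holds with $b^\varepsilon$ in place of $b_j^\varepsilon$.

In either case, (11) and (12) yield
$$\sup_{[0,T]}\|u-w_j\|_2^2\le\eta^2+16LT\eta+C/j.$$
Use (10), let $j\to\infty$, and then let $\eta\to0$. ∎

**Proof of part 1.** By Lemma 4(c), choose dyadic permutations $\sigma^{(k)}$ with $U_{\sigma^{(k)}}\to P$ weakly. Factor each by Lemma 4(a), and use the identity in the last $2d$ blocks.

Fix a dense sequence $(h_i)$ in $L^2$. Proposition 7 provides a stage $j_k\ge k$ such that
$$\|(S_{\varepsilon,\kappa}-U_{\sigma^{(k)}})h_i\|_2\le1/k\qquad(i\le k)$$
whenever (9) holds with $j=j_k$ and $R=k$. Take $\ell_k=\theta_{j_k}r_{j_k}$. Every kernel satisfies $\|\rho\|_*\le k$ for large $k$, and all the operators are contractions. The conclusion follows. ∎

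**Proof of part 2.** Apply part 1, with $\kappa_k=0$ and $\varepsilon_k=\ell_k$, to the adjoint of $f\mapsto f\circ\mathcal T$. If $X_k$ is the time-one flow map, then
$$f\circ X_k=S_{\varepsilon_k,0}^*f\rightharpoonup f\circ\mathcal T.$$
The norms agree, so the convergence is strong. Taking $f=\cos2\pi\xi_i$ and $f=\sin2\pi\xi_i$ shows that $X_k\to\mathcal T$ in measure. ∎

## 5. Proof of Theorem A, part 3

Let $j\to\infty$ through the even stages assigned to $(\sigma,m)$. Take $\varepsilon=0$ and $\kappa=\theta_j^2r_j^2$.

For each block, let $P_l$ be the corresponding permutation operator from Lemma 4(a), or averaging operator from Lemma 4(b). We claim that the solution operator across block $l$ converges strongly to $P_l$. This gives $S_{0,\kappa}\to E_mU_\sigma$ strongly. Lemma 4(c) and a diagonal argument then prove part 3.

Start the block with a test function $f$. Choose a test function $f^+$ with $\|f^+-P_lf\|_2\le\eta$. Constants $C$ below may depend on $f$ and $f^+$, but not on $j$.

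**Before the pause.** Here $b=b_j$. By Lemmas 5 and 6, at the start of the pause,
$$\|u-w^-[f]\|_2^2\le\theta_j^2\|\nabla f\|_\infty^2\big(C_j^2+\lambda_*(C_j')^2\big)\le C/j^2.$$
Let $\tilde\sigma$ be the elementary permutation used in this block at stage $j$. By (5) and (6), at that time
$$\|u-f\circ\tilde\sigma^{-1}\circ F_j^{-1}\|_2\to0.$$

**During the pause.** We have
$$f\circ\tilde\sigma^{-1}=P_lf+\partial_yV_j,\qquad\|V_j\|_\infty\le C/q_j,\tag{13}$$
where $V_j$ vanishes outside the core.

For a permutation block, take $V_j=0$. For a digit swap, consider a dyadic $y$-interval of length $1/(mq_j)$ in the core. The mean of $f\circ\tilde\sigma^{-1}$ on it differs from $P_lf$ by at most $\|\nabla f\|_\infty/q_j$. On each dyadic interval of length $1/m$, the means agree exactly. So the primitive of $f\circ\tilde\sigma^{-1}-P_lf$ from $y=-3/8$ satisfies (13).

Since $F_j$ preserves measure,
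$$(\partial_yV_j)\circ F_j^{-1}=\operatorname{div}\big((V_j\,\partial_yF_j)\circ F_j^{-1}\big)$$
in distributions. During the pause, $u$ evolves by the heat equation. By (4) and (7),
$$\big\|e^{\kappa T_j\Delta}\big((\partial_yV_j)\circ F_j^{-1}\big)\big\|_2\le\frac{CC_jr_j}{q_j\sqrt{\kappa T_j}}\le\frac Cj.$$
By Lemma 5(a), the same heat operator changes $f^+\circ F_j^{-1}$ by at most $C\sqrt\kappa\,C_j/r_j=C/j$ in $L^2$. Thus, at the end of the pause,
$$\|u-w^+[f^+]\|_2\le\eta+o(1).$$

**After the pause.** Apply Lemma 6 with $v=b$, $v_1=b_j$, $A=A_j$ and $w=w^+[f^+]$. By Lemma 5(a) and (8), the squared error increases by at most
$$C\Big(\kappa+\frac{\theta_j^4r_j^4}{j^2\kappa}\Big)\frac{C_j^2}{r_j^2}\le\frac C{j^2}.$$
At the end of the block, therefore, $\|u-P_lf\|_2\le2\eta+o(1)$. Since $\eta$ is arbitrary, the claim follows by density and contraction. ∎

## 6. Proof of Theorem B

For a tuple $\alpha$, let $\ell_k^\alpha$ run through the numbers $\theta_jr_j$ of the odd stages assigned to it. For $\zeta\in(0,1)$ and $t\ge0$, define almost everywhere

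$$Z_t^\alpha(\zeta,\xi)=\big(\zeta+t,\ Y_{\zeta+t}Y_\zeta^{-1}\xi\big).$$

Each $Z_t^\alpha$ is a measure-preserving bijection of $\mathbb T^{d+1}$, modulo null sets. Note also that $B^\varepsilon=(1,b^\varepsilon)$.

**Convergence of solutions.** It suffices to treat
$$U_0(\zeta,\xi)=\chi(\zeta)f(Y_\zeta^{-1}\xi),\qquad\chi\in C_c^\infty(0,1),\quad|\chi|,|f|\le1,$$
because these functions span a dense subspace of $L^2$.

Take $T$ to be an integer, and let $w_j$ be the function from the proof of Proposition 7 on $[0,T+1]$. Set
$$\tilde w_j(t,\zeta,\xi)=\chi(\zeta-t)\,w_j(\zeta,\xi)\qquad(t<\zeta<t+1),$$
extended periodically in $\zeta$. By (10) and bounded convergence,
$$\limsup_j\sup_{t\le T}\|\tilde w_j(t)-U_0\circ(Z^\alpha_t)^{-1}\|_2^2\le(T+1)\eta^2.$$

Moreover,
$$(\partial_t+\partial_\zeta+b_j^\varepsilon\cdot\nabla_\xi)\tilde w_j=\chi(\zeta-t)\,(\partial_\zeta w_j+b_j^\varepsilon\cdot\nabla_\xi w_j).$$
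Thus (12), with $T+1$ in place of $T$, bounds the $L^1$ norm of this residual. Estimate (11) holds for the full spatial gradient of $\tilde w_j$, since it included the time derivative of $w_j$.

Apply Lemma 6 on $\mathbb T^{d+1}$, with the same two cases as in Proposition 7 and with $A_j$ extended by a zero row and column. Letting $j\to\infty$ and then $\eta\to0$ gives convergence in $C([0,T];L^2)$.

**Convergence of flows.** For $\kappa=0$, the solution operators and their limits are unitary. Their adjoints therefore converge strongly too. As in the proof of Theorem A(2), the flows converge to $Z_t^\alpha$ in measure for each $t$.

The trajectories are uniformly Lipschitz in time, so the flows converge in $L^1(\mathbb T^{d+1};C([0,T]))$ to a version of $Z^\alpha$. Since $B^\varepsilon\to B$ uniformly, almost every limit trajectory solves the ODE for $B$. Thus $Z^\alpha$ is a measure-preserving flow of $B$.

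**Infinitely many limits.** Put $V(\zeta,\xi)=U_0(\zeta,\Phi_\zeta\xi)$. Take a tuple whose only nontrivial entry is $\sigma$, in block $l$. Then $Y_{\zeta+1}Y_\zeta^{-1}=\Phi_\zeta\sigma\Phi_\zeta^{-1}$, so the limit solution satisfies
$$U(1,\zeta,\Phi_\zeta\xi)=V(\zeta,\sigma^{-1}\xi).$$

Suppose there are only finitely many limits at time one. Then, for each block, $V$ has a finite orbit under the group of elementary permutations.

On every sufficiently fine mesh $1/m$, a given elementary permutation is even on each line. It therefore belongs to a product of alternating groups of degree $3m/4$. For large $m$, these simple groups act trivially on the finite orbit. So $V$ is invariant under all elementary permutations.

By Lemma 4(a), $V$ is invariant under all dyadic permutations, and is therefore independent of $\xi$. Hence $U_0$ depends only on $\zeta$. ∎
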